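\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{DefLem}[Thm]{Definition/Lemma}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Rem}[Thm]{Remark}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\ch}{char}

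\begin{document}

\title{\bf Leal's ramification bound for schemes over discrete valuation rings
of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I.~Leal's conjecture on the wild ramification of the \'etale cohomology of
semi-stable pairs over a henselian discrete valuation ring is proven.
This extends results of I.~Leal, H.~Hu and J.-B.~Teyssier in equal
characteristic to mixed characteristic. The bound is obtained for the nearby
cycles themselves, and for regular log smooth schemes whose special fibre need
not be reduced. The proof rests on two results: a ramification bound for the
cohomology of perfectoid tubes, and a lifting theorem for finite \'etale
coverings whose hypothesis concerns only the generic points of the special
fibre. As applications, Swan conductors are estimated, and the ramification of
the field needed for the stable reduction of a wild covering of curves is
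bounded.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $\O$ be a henselian discrete valuation ring with uniformizer $\pi$,
fraction field $K$ and perfect residue field $k$ of characteristic $p>0$.
By the \emph{tameness theorem} of M.~Rapoport and Th.~Zink (cf.\ \cite{RZ82},
and \cite{Nak98} for log smooth schemes) the wild inertia group of $K$ acts
trivially on
\[ H^i(X_{\ol K},\Z/n),\qquad p\nmid n, \]
whenever $X$ is proper and semi-stable over $\O$. This fails for coefficients
which are wildly ramified along the special fibre $X_s$, and one asks which of
the ramification groups $G_K^u$ in the upper numbering still act trivially.
The generic points of $X_s$ have imperfect residue fields in general, so the
ramification of the coefficients is measured by the logarithmic filtration of
A.~Abbes and T.~Saito (cf.\ \cite{AS02}). In these terms I.~Leal proposed the
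following answer (cf.\ \cite{Lea19}, \cite{HT21}; the notions are recalled in
\ref{pair}).

\begin{Conj}[I.~Leal]\label{conj}
Let $(X,Z)$ be a proper semi-stable pair over $\O$ and $U=X\setminus Z$. Let
$\F$ be a locally constant sheaf of finite abelian groups of order prime to $p$
on $U$, tamely ramified along $Z_K$. If the logarithmic slopes of $\F$ at the
generic points of $X_s$ are at most $r$, then $G_K^u$ acts trivially on
$H^i_c(U_{\ol K},\F)$ for all $i$ and all $u>r$.
\end{Conj}

The following cases are known.

\begin{Thm}[I.~Leal, H.~Hu, J.-B.~Teyssier]
Let $\ch K=p$. Then \ref{conj} holds
\begin{enumerate}
\item for sheaves of rank one on strictly semi-stable curves
(cf.\ \cite{Lea19}),
\item in the geometric situation, where $\O$ comes from a curve over a perfect
field, for smooth $X$ (cf.\ \cite{HT21}) and for semi-stable $X$
(cf.\ \cite{Hu23}).
\end{enumerate}
\end{Thm}

The proofs of 2.\ use singular supports and characteristic cycles on smooth
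varieties over a field, and so they depend on a ground field inside $\O$. We
know of no earlier proof of the conjecture in mixed characteristic. Here it
will be proven in every characteristic, in a stronger form: the statement is
local on $X$, and the components of $X_s$ may have multiplicities.

\begin{Thm}[Ramification bound for nearby cycles]\label{intro-main}
Let $(X,Z)$ be a log smooth pair over $\O$ in the sense of \ref{pair}, and let
$j:U=X\setminus Z\to X_K$ be the inclusion. Let $\F$ be a locally constant
sheaf of finite abelian groups of order prime to $p$ on $U$, tamely ramified
along $Z_K$. For a generic point $\pp$ of $X_s$ let $e_\pp$ be its multiplicity
and $r_\pp$ the largest logarithmic slope of $\F$ at $\pp$. Then for
\[ u>\max_\pp\; r_\pp/e_\pp \]
the group $G_K^u$ acts trivially on all the sheaves $R^i\Psi(j_!\F)$. If $X$ is
proper, it also acts trivially on $H^i_c(U_{\ol K},\F)$ and
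$H^i(U_{\ol K},\F)$. In particular, Conjecture \ref{conj} is true.
\end{Thm}

For $\ch K=0$ the tameness along $Z_K$ is automatic, and ramification indices
divisible by $p$ are allowed there. The case $X=\Spec\O$ shows that the bound
cannot be lowered.

The proof starts from the following observation. In equal characteristic one
can move the uniformizer in a connected family of automorphisms of $k[[\pi]]$.
A $p$-adic field has no such families. But for complete algebraically closed
fields $C$ over $K$ the truncated rings $\O_C/\pi^m$ have many
$\O$-homomorphisms, and these act on the tilts $C^\flat$ of P.~Scholze
(cf.\ \cite{Sch12}). This leads to the first tool.

\begin{Thm}[Ramification of tubes, cf.\ \ref{tube}]
Let $\O$ be complete and $k$ algebraically closed, and let $m\ge2$. Let $f$ be
an element of the $\pi$-adically complete flat lift to $\O$ of a perfect
$k$-algebra. Then $G_K^{m-1}$ acts trivially on the geometric \'etale
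cohomology, with finite coefficients prime to $p$, of the tube
$\{|f|\le|\pi|^m\}$.
\end{Thm}

The second tool is the lifting theorem \ref{lift}. It shows that a finite
\'etale covering of a small affinoid in $X$ receives a morphism from such a
tube which is injective on cohomology. The radius of the tube is determined by
the ramification at the generic points of $X_s$ alone. Together the two
theorems give \ref{intro-main} up to an additive constant, which is then removed
by tame coverings.

Several ingredients have a history. The description of ramification by
truncated valuation rings and approximate points is due to P.~Deligne and
J.-M.~Fontaine (cf.\ \cite{Del84}, \cite{Fon85}). For the connected components
of tubes around finite flat $\O$-algebras, the analogue of the theorem on tubes
is the definition of the filtration in \cite{AS02}. The tower of roots of
coordinates and almost purity go back to G.~Faltings (cf.\ \cite{Fal02}). Period
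rings like those of Section~\ref{sec-lift} were related to ramification by
P.~Colmez (cf.\ \cite{Col08}), and the reduction to generic points in
\ref{lift} is in the spirit of T.~Tsuji's purity theorem (cf.\ \cite{Tsu11}).

As an application, Swan conductors are bounded in \ref{swan}. For curves the
following consequence will be deduced.

\begin{Thm}[Stable reduction of coverings, cf.\ \ref{stable}]
Let $(X,Z)$ be a proper semi-stable pair of relative dimension one. Let $Y$ be
a smooth geometrically connected curve of genus at least $2$ with a finite map
to $X_K$, \'etale over $U$ and tame along $Z_K$. If the logarithmic slopes of
this covering at the generic points of $X_s$ are at most $r$, then $Y$ has
stable reduction over a finite Galois extension $L|K$ with $\Gal(L|K)^u=1$ for
all $u>r$.
\end{Thm}

\section{Geometry over truncated valuation rings}

In this section and the next, $\O$ is complete and $k$ is algebraically closed.
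The completion of an algebraic closure of $K$ is denoted by $C_K$.

\begin{Rem}[Ramification groups]\label{AS}
Let $F$ be a complete discretely valued field with normalized valuation $v_F$
and any residue field of characteristic $p$. For rational $c>0$ we write
$G_F^{(c)}$ for the non-logarithmic and $G_F^c$ for the logarithmic ramification
groups. The latter are pro-$p$ groups. The following facts will be used
(cf.\ \cite{AS02} Thm.~3.3, Prop.~3.7, Prop.~3.15).
\begin{enumerate}
\item Let $E$ be a finite \'etale $F$-algebra with ring of integers
$\O_E=\O_F[Z_1,\dots,Z_h]/I$. Consider the affinoid subdomain of the unit
polydisc given by $v_F(f)\ge c$ for all $f\in I$. The inclusion of $\Spec E$
induces a bijection from the set of $G_F^{(c)}$-orbits in
$\Hom_F(E,F^{\rm sep})$ to the set of geometric connected components of this
affinoid.
\item We have $G_F^{(c+1)}\subseteq G_F^c$. If the residue field is perfect,
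this is an equality, and $G_F^c$ is the classical group in the upper numbering.
\item If $F'|F$ is finite and separable with ramification index $e$, then
$G_{F'}^{ec}\subseteq G_F^c$, with equality if $F'|F$ is tame.
\end{enumerate}
\end{Rem}

\begin{Def}
For an integer $m\ge2$ let $\Cat_m$ be the following category. Its objects are
the complete algebraically closed valued fields $C$ of rank one over $K$. A
morphism $C\to C'$ is a homomorphism of $\O$-algebras
\[ \varphi:\O_C/\pi^m\longrightarrow\O_{C'}/\pi^m. \]
Every isometric $K$-embedding gives such a morphism. In particular $G_K$ acts
on the object $C_K$.
\end{Def}

\begin{Prp}\label{functor}
Let $H$ be a functor from $\Cat_m$ to abelian groups which sends every morphism
to an isomorphism. Then $G_K^{m-1}$ acts trivially on $H(C_K)$.
\end{Prp}

\begin{proof}
Put $C=C_K$ and let $\sigma\in G_K^{m-1}=G_K^{(m)}$. We will construct an object
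$\Omega$ containing $C$, an isometric $C$-automorphism $g$ of $\Omega$ and a
morphism $\varphi:C\to\Omega$ in $\Cat_m$ with
\begin{equation}\label{inter}
g\circ\varphi=\varphi\circ\sigma .
\end{equation}
This suffices. The inclusion $\iota:C\to\Omega$ satisfies $g\iota=\iota$, so
$H(g)$ is the identity. Then $H(\varphi)=H(\varphi)H(\sigma)$, and $H(\sigma)$ is
the identity.

First fix a finite Galois extension $L\ne K$ of $K$ in $C$. It is totally
ramified, so $\O_L=\O[z_0]$ for a uniformizer $z_0$. Let $f$ be the minimal
polynomial of $z_0$, with roots $z_i$, and write $\sigma z_0=s(z_0)$ with
$s\in\O[Z]$. The set
\[ \Sigma=\{z\in C: |f(z)|\le|\pi|^m\} \]
is a finite disjoint union of closed discs. By \ref{AS}.1 the points $z_0$ and
$\sigma z_0$ lie in the same one, say $D$. Its radius $\rho$ satisfies
\[ |\pi|^m=\prod_i\max(\rho,|z_0-z_i|). \]
So $\rho<1$. There are at least two factors and all are less than $1$, hence
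$\rho>|\pi|^m$.

The polynomial $s$ is not constant, and $f$ divides $f\circ s$ in $\O[Z]$.
Therefore $s(D)$ is a closed disc in $\Sigma$. It contains $\sigma z_0$, so
$s(D)\subseteq D$. If $n$ is the order of $\sigma$ on $L$, the iterate
$s^{\circ n}$ is congruent to $Z$ modulo $f$. Thus
$|s^{\circ n}(z)-z|\le|\pi|^m<\rho$ on $D$, and $s^{\circ n}(D)$ has diameter
$\rho$. It follows that $s(D)=D$.

The supremum norm on $D$ defines an absolute value on $C(Z)$, and we have just
seen that $Z\mapsto s(Z)$ preserves it. Extend the absolute value to an
algebraic closure $\Omega_L$ of $C(Z)$. The field $C(Z)$ is finite over
$C(s(Z))$, and any two extensions of the absolute value are conjugate. So
$Z\mapsto s(Z)$ extends to an isometric $C$-automorphism $g_L$ of $\Omega_L$.
Since $|f(Z)|\le|\pi|^m$, there is an $\O$-homomorphism
\[ \varphi_L:\O_L\longrightarrow\O_{\Omega_L}/\pi^m,\qquad z_0\longmapsto Z, \]
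and it satisfies $g_L\varphi_L=\varphi_L\sigma$.

Now choose an ultrafilter on the set of all these $L$ which contains the set
$\{L':L'\supseteq L\}$ for every $L$. The bounded families in
$\prod_L\Omega_L$, modulo those whose absolute values tend to $0$ along the
ultrafilter, form an algebraically closed valued field over $C$. Let $\Omega$ be
its completion. The $g_L$ induce an isometric $C$-automorphism $g$ of $\Omega$.
The $\varphi_L$ induce a homomorphism $\varphi$ from
$\varinjlim_L\O_L/\pi^m=\O_C/\pi^m$ to $\O_\Omega/\pi^m$, and \eqref{inter}
holds.
\end{proof}

\begin{Rem}[Witt vectors and tilting]\label{witt}
For a perfect $k$-algebra $P$ let $W(P)$ be the $\pi$-adically complete and
$\pi$-torsion free $\O$-algebra with $W(P)/\pi=P$. It is the ring of Witt
vectors with scalars extended to $\O$ if $\ch K=0$, and $P[[\pi]]$ if
$\ch K=p$. We write $[x]$ for Teichm\"uller lifts.
\begin{enumerate}
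\item If $A$ is a $\pi$-adically complete $\O$-algebra, every $k$-homomorphism
$P\to A/\pi$ lifts uniquely to an $\O$-homomorphism $W(P)\to A$.
\item Let $(\cS,S)$ be a perfectoid affinoid algebra over a perfectoid
extension of $K$ which contains a compatible system of $p$-power roots of
$\pi$. This system defines an element $t$ of
$S^\flat=\varprojlim_{x\mapsto x^p}S/\pi$, and $S^\flat/t=S/\pi$
(cf.\ \cite{Sch12} Prop.~5.17, Lem.~6.2). By 1.\ we get a surjection
\[ \theta:W(S^\flat)\longrightarrow S,\qquad [x]\longmapsto x^\sharp . \]
Its kernel is generated by $\xi=[t]-\pi$. Indeed, if $\theta(w)=0$, then
$w=a\xi+\pi w'$ with $\theta(w')=0$, and one iterates. The element $\xi$ is not
a zero divisor, because its reduction $t$ is not.
\item Tilting identifies the topological spaces and the \'etale sites of a
perfectoid space and of its tilt (cf.\ \cite{Sch12} Thm.~6.3, Thm.~7.12).
\item Let $Y$ be a perfectoid space over a complete algebraically closed field
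of characteristic $p$, and $\G$ an \'etale sheaf on $Y$ killed by an integer
prime to $p$. Then $H^i(Y,\G)$ does not change under base change to a larger
complete algebraically closed field (cf.\ \cite{Sch17} Thm.~19.5~(iii)).
\end{enumerate}
For $C\in\Cat_m$ we choose roots of $\pi$ in $C$ and write $t_C$, $\theta_C$,
$\xi_C$ for the objects of 2.\ attached to $S=\O_C$.
\end{Rem}

\begin{Lem}\label{tilt}
A morphism $\varphi:C\to C'$ in $\Cat_m$ functorially induces an isometric
$k$-embedding $\varphi^\flat:C^\flat\to C'^\flat$, and in $W(\O_{C'}^\flat)$ we
have the equality of ideals
\[ \bigl(W(\varphi^\flat)(\xi_C),\,\pi^m\bigr)=\bigl(\xi_{C'},\,\pi^m\bigr). \]
\end{Lem}

\begin{proof}
Reducing $\varphi$ modulo $\pi$ and taking the limit over the Frobenius gives
$\varphi^\flat:\O_C^\flat\to\O_{C'}^\flat$. The two maps
$\theta_{C'}\circ W(\varphi^\flat)$ and $\varphi\circ\theta_C$ from
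$W(\O_C^\flat)$ to $\O_{C'}/\pi^m$ agree modulo $\pi$, so they agree by
\ref{witt}.1. In particular $\varphi^\flat(t_C)^\sharp\equiv\pi$ modulo $\pi^m$,
hence $|\varphi^\flat(t_C)|=|t_C|$. A ring homomorphism preserves divisibility
between powers of an element and powers of $t_C$. So $\varphi^\flat$ is
isometric.

Furthermore, we get $W(\varphi^\flat)(\xi_C)=a\xi_{C'}+b\pi^m$ for some $a,b$.
Let $k'$ be the residue field of $C'^\flat$. In $W(k')$ this equation becomes
$-\pi=-\ol a\pi+\ol b\pi^m$. Since $m\ge2$, the image of $a$ in $k'$ is $1$.
So $a$ is a unit.
\end{proof}

\begin{Def}[Tubes]
Let $P$ be a perfect $k$-algebra and $C\in\Cat_m$. The $\pi$-adic completion
$P_C$ of $W(P)\otimes_\O\O_C$ is flat over $\O_C$, and
$P_C/\pi=P\otimes_k\O_C/\pi$. So $P_C[1/\pi]$ is a perfectoid $C$-algebra with
tilt $(P\widehat\otimes_k\O_C^\flat)[1/t_C]$, and $x^\sharp=[x]$ for $x\in P$
(cf.\ \cite{Sch12} Thm.~5.2). Let $Y_C$ be the adic spectrum of $P_C[1/\pi]$ and
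the integral closure of $P_C$. For $f\in W(P)$ the rational subset
\[ Y_C(f,m)=\{\,|f|\le|\pi|^m\,\}\subseteq Y_C \]
is called a \emph{tube}. It is affinoid perfectoid. For $\tau\in P$ and a
finite abelian group $M$ of order prime to $p$, let $M_\tau$ be the extension by
zero of the constant sheaf $M$ on the open subset $\{[\tau]\ne0\}$.
\end{Def}

\begin{Thm}[Ramification of tubes]\label{tube}
For $m\ge2$ the group $G_K^{m-1}$ acts trivially on
$H^i(Y_{C_K}(f,m),M_\tau)$ for all $i$.
\end{Thm}

\begin{proof}
Let $\varphi:C\to C'$ be a morphism in $\Cat_m$. The map
$\mathrm{id}_P\otimes\varphi^\flat$ defines a morphism
$\Phi:Y_{C'}^\flat\to Y_C^\flat$, which identifies $Y_{C'}^\flat$ with the base
change of $Y_C^\flat$ along $\varphi^\flat$. We claim that
\[ \Phi^{-1}\bigl(Y_C(f,m)^\flat\bigr)=Y_{C'}(f,m)^\flat . \]
A point of $Y_{C'}^\flat$ is represented by a perfectoid affinoid field
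$(\Omega,\Omega^+)$ over $(C'^\flat,\O_{C'}^\flat)$ and a $k$-homomorphism
$x:P\to\Omega^+$. By \ref{witt}.2 the untilt of $\Omega^+$ over $C'$ is
$W(\Omega^+)/\xi_{C'}$, and the value of $f$ at the corresponding point of
$Y_{C'}$ is the class of $W(x)(f)$. So the point lies in the tube if and only if
\[ W(x)(f)\in(\xi_{C'},\pi^m)\,W(\Omega^+). \]
Its image under $\Phi$ is represented by the same $x$, with $\Omega$ regarded
over $C^\flat$ via $\varphi^\flat$. So the image lies in the tube if and only if
\[ W(x)(f)\in\bigl(W(\varphi^\flat)(\xi_C),\pi^m\bigr)\,W(\Omega^+). \]
By \ref{tilt} the two conditions coincide, and the claim follows.

On the tilts the subset $\{[\tau]\neq0\}$ is $\{\tau\ne0\}$, so
$\Phi^*M_\tau=M_\tau$. Thus
\[ H(C)=H^i\bigl(Y_C(f,m)^\flat,M_\tau\bigr)=H^i\bigl(Y_C(f,m),M_\tau\bigr) \]
is a functor on $\Cat_m$. On $K$-embeddings of fields it is the usual pullback,
since tilting is functorial. By \ref{witt}.4 it sends every morphism to an
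isomorphism. Now apply \ref{functor}.
\end{proof}

\section{Lifting of coverings to tubes}\label{sec-lift}

\begin{Not}\label{chart}
Fix integers $0\le a\le b\le d$ and $e_0,\dots,e_a\ge1$ with $p\nmid e_0$. Put
\[ Q=\O[T_0,\dots,T_d]/(T_0^{e_0}\cdots T_a^{e_a}-\pi). \tag{A} \]
\begin{enumerate}
\item Let $R$ be the $\pi$-adic completion of an \'etale $Q$-algebra, and $B$ a
finite \'etale $R[1/\pi]$-algebra of constant rank.
\item For a minimal prime $\pp$ of $R/\pi$ let $R_\pp$ be the \emph{completed}
local ring of $R$ at $\pp$. Let $F_\pp$ be its fraction field and
$B_\pp=B\otimes_RR_\pp$. Exactly one $T_i$ lies in $\pp$, and $i\le a$. It is a
uniformizer of $R_\pp$, and the other coordinates form a $p$-basis of the
residue field. The valuation of $\pi$ in $R_\pp$ is $e_\pp=e_i$.
\item Let $R_n=R[T_0^{1/p^n},\dots,T_d^{1/p^n}]$ be the finite free $R$-algebra
obtained by formally adjoining these roots. Let $R_\infty$ be the $\pi$-adic
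completion of $\varinjlim R_n$. Via
$\pi^{1/p^n}=\prod_{i\le a}T_i^{e_i/p^n}$ the ring $R_\infty[1/\pi]$ is an
algebra over the completion $K_\infty$ of $K(\pi^{1/p^\infty})$, which is a
perfectoid field.
\item Put $\cS=B\otimes_RR_\infty$, and let $S\subseteq\cS$ be the ring of
power-bounded elements.
\end{enumerate}
An index $\pp$ will indicate that a construction is applied to $(R_\pp,B_\pp)$
instead of $(R,B)$.
\end{Not}

\begin{Lem}\label{max}
\begin{enumerate}
\item $\cS$ and all $\cS_\pp$ are perfectoid $K_\infty$-algebras.
\item $S$ is integral over $R_\infty$, and the map
$\cS/S\to\bigoplus_\pp\cS_\pp/S_\pp$ is injective.
\end{enumerate}
\end{Lem}

\begin{proof}
1.) The ring $R_\infty$ is complete and $\pi$-torsion free, and $R_\infty/\pi$
is \'etale over
\[ k[T_0^{1/p^\infty},\dots,T_d^{1/p^\infty}]/(T_0^{e_0}\cdots T_a^{e_a}). \]
So the Frobenius induces an isomorphism $R_\infty/\pi^{1/p}\to R_\infty/\pi$,
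and $R_\infty[1/\pi]$ is perfectoid (cf.\ \cite{Sch12} Thm.~5.2). By almost
purity, finite \'etale algebras over a perfectoid algebra are perfectoid
(cf.\ \cite{Sch12} Thm.~7.9). The same argument applies at $\pp$, since
$R_{\pp,\infty}/\pi$ is a localization of $R_\infty/\pi$.

2.) Let $T_i\in\pp$. The quotient of $R_{\pp,n}$ by $T_i^{1/p^n}$ is a field,
because the other coordinates form a $p$-basis. So $R_{\pp,n}$ is a discrete
valuation ring, and $R_{\pp,\infty}$ is the valuation ring of a complete field
of rank one. The algebra $\cS_\pp$ is a finite product of finite extensions of
this field. Hence the characteristic polynomial of an element of $S_\pp$ has
coefficients in $R_{\pp,\infty}$.

The ring $R/\pi$ is \'etale over a hypersurface ring, so it has no embedded
primes and injects into $\prod_\pp R_\pp/\pi$. As the $R_n$ are free over $R$,
also $R_\infty/\pi$ injects into $\prod_\pp R_{\pp,\infty}/\pi$. Therefore an
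element of $R_\infty[1/\pi]$ lies in $R_\infty$ as soon as it maps into every
$R_{\pp,\infty}$.

Now let $x\in\cS$ map into every $S_\pp$, as all elements of $S$ do. By the
above, its characteristic polynomial over $R_\infty[1/\pi]$ has coefficients in
$R_\infty$. So $x$ is integral over $R_\infty$, and in particular $x\in S$.
\end{proof}

The chosen roots of $T_i$ and $\pi$ define elements $t_i$ and
$t=t_0^{e_0}\cdots t_a^{e_a}$ of $S^\flat$. As before we put $\xi=[t]-\pi$.

\begin{DefLem}\label{rings}
For $m\ge2$ and $n\ge1$ put
\[ A_m=W(S^\flat)[y]/(\pi^my-\xi),\qquad A_{m,n}=A_m/y^n, \]
and let $D_m$ be the $\pi$-adic completion of $A_m$. The map $\theta$ extends to
these rings by $y\mapsto0$. Since $\xi\in\pi^mA_m$, there is an
$\O$-homomorphism
\[ \psi:S=W(S^\flat)/\xi\longrightarrow D_m/\pi^m, \]
and $\theta\psi$ is the reduction modulo $\pi^m$. The following holds.
\begin{enumerate}
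\item $A_{m,n}$ is $\pi$-torsion free and $\pi$-adically complete.
\item An element of $A_{m,n}[1/\pi]$ lies in $A_{m,n}$ if it maps into
$A_{\pp,m,n}$ for every $\pp$.
\item There are homomorphisms of $W(S^\flat)$-algebras, compatible with
$\theta$,
\[ D_m\longrightarrow\varprojlim_nA_{m,n}\longrightarrow D_{m+1}. \]
\end{enumerate}
\end{DefLem}

\begin{proof}
If $yg=(\pi^my-\xi)h$ in $W(S^\flat)[y]$, then $\xi h(0)=0$, so $y$ divides $h$.
Hence $y$ is not a zero divisor in $A_m$. As $A_m/y=S$, the powers of $y$ give a
finite filtration of $A_{m,n}$ with graded pieces $S$. This proves 1.

Since $S$ is flat over $\O$, the module $A_{m,n}[1/\pi]/A_{m,n}$ inherits a
finite filtration with graded pieces $\cS/S$. The same holds compatibly at every
$\pp$. So 2.\ follows from \ref{max}.2.

The first map in 3.\ exists by 1. The homomorphism $A_m\to A_{m+1}$,
$y\mapsto\pi y$, induces maps $A_{m,n}\to A_{m+1}/\pi^n$, and the second map is
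their limit.
\end{proof}

\begin{Lem}\label{base}
For $m\ge2$ there is an $\O$-homomorphism $\lambda:R\to D_m$ such that
\[ \lambda(T_i)=[t_i]\ \text{ for } i\ge1,\qquad
   \lambda\equiv\psi \pmod{\pi^{m-1}}, \]
and such that $\theta\lambda$ is the canonical map $R\to S$. There are maps
$\lambda_\pp:R_\pp\to D_{\pp,m}$ with the same properties, compatible with
$\lambda$.
\end{Lem}

\begin{proof}
The element $v=1+\pi^{m-1}y$ satisfies $\pi v=[t]$. Since $p\nmid e_0$, it has a
unique $e_0$-th root $w$ in $1+\pi^{m-1}D_m$, and $\theta(w)=1$. Put
$\lambda(T_0)=[t_0]w^{-1}$ and $\lambda(T_i)=[t_i]$ for $i\ge1$. Then
\[ \lambda(T_0)^{e_0}\cdots\lambda(T_a)^{e_a}=[t]v^{-1}=\pi . \]
So $\lambda$ is defined on $Q$, where it is congruent to $\psi$ modulo
$\pi^{m-1}$. All $R/\pi^n$ are formally \'etale over $Q/\pi^n$. Hence $\lambda$
has a unique extension to $R$ which is congruent to $\psi$ modulo $\pi^{m-1}$.
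The map $\theta\lambda$ and the canonical map agree on $Q$ and modulo $\pi$, so
they are equal. The same argument applies to $R_\pp$, and the compatibility
follows from the uniqueness.
\end{proof}

\begin{Lem}\label{generic}
Let $m\ge2$ and $c=e_\pp(m-1)$. Assume that $G_{F_\pp}^{(c)}$ acts trivially on
$\Hom_{F_\pp}(B_\pp,F_\pp^{\rm sep})$. Then $\lambda_\pp$ extends to a
homomorphism $B_\pp\to D_{\pp,m}[1/\pi]$ whose composite with $\theta$ is the
canonical map $\alpha:B_\pp\to\cS_\pp$.
\end{Lem}

\begin{proof}
Write $F=F_\pp$, $E=B_\pp$ and $D=D_{\pp,m}$, and regard $D$ as an
$\O_F$-algebra via $\lambda_\pp$. Choose a presentation
$\O_E=\O_F[Z_1,\dots,Z_h]/(f_1,\dots,f_l)$, with $z_i$ the class of $Z_i$. The
affinoid of \ref{AS}.1 has the algebra
\[ \cA=F\langle Z_1,\dots,Z_h,w_1,\dots,w_l\rangle/(\pi^{m-1}w_\nu-f_\nu)_\nu . \]
Let $\varepsilon:\cA\to E$ be given by $Z_i\mapsto z_i$ and $w_\nu\mapsto0$.
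Let $F'|F$ be a finite Galois extension which splits $E$. By the assumption and
\ref{AS}.1, every geometric connected component of the affinoid contains exactly
one geometric point of $\Spec E$. So the idempotents of $E\otimes_FF'$ lift
uniquely to $\cA\otimes_FF'$. This gives a Galois equivariant algebra section of
$\varepsilon\otimes F'$, which descends to a section $s:E\to\cA$ of
$\varepsilon$.

We have $\alpha(\O_E)\subseteq S_\pp$. Choose $\tilde z_i\in W(S_\pp^\flat)$
with $\theta(\tilde z_i)=\alpha(z_i)$. Their classes in $D/\pi^m$ are
$\psi\alpha(z_i)$. Since $\lambda_\pp\equiv\psi$ modulo $\pi^{m-1}$, we get
\[ f_\nu(\tilde z)\equiv\psi\alpha\bigl(f_\nu(z)\bigr)=0\pmod{\pi^{m-1}D}. \]
Write $f_\nu(\tilde z)=\pi^{m-1}\tilde w_\nu$ with $\tilde w_\nu\in D$. As $D$ is
complete, $Z_i\mapsto\tilde z_i$ and $w_\nu\mapsto\tilde w_\nu$ define an
$F$-homomorphism $\beta:\cA\to D[1/\pi]$. The continuous maps $\theta\beta$ and
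$\alpha\varepsilon$ agree on $F$ and on the variables, so they are equal. Thus
$\beta s$ is the required extension.
\end{proof}

\begin{Thm}[Lifting theorem]\label{lift}
Let $m\ge2$, and assume that the hypothesis of \ref{generic} holds for every
minimal prime $\pp$ of $R/\pi$. Then there is a $K$-homomorphism
\[ \Lambda:B\longrightarrow D_{m+1}[1/\pi] \]
which extends the composite of $\lambda$ with $D_m\to D_{m+1}$, and such that
$\theta\Lambda$ is the canonical map $B\to\cS$.
\end{Thm}

\begin{proof}
Regard $A_{m,n}$ as an $R$-algebra via $\lambda$. The kernel of
$\theta:A_{m,n}[1/\pi]\to\cS$ is nilpotent, and $B$ is \'etale over $R[1/\pi]$.
So $B\to\cS$ lifts uniquely to an $R$-homomorphism
\[ \Lambda_n:B\longrightarrow A_{m,n}[1/\pi], \]
and these maps are compatible in $n$.

Fix $x\in B$. Choose $h\ge0$ such that, for each of the finitely many $\pp$,
the map of \ref{generic} sends $\pi^hx$ into the image of $D_{\pp,m}$. By the
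uniqueness of \'etale liftings the two composites
\[ B\to A_{m,n}[1/\pi]\to A_{\pp,m,n}[1/\pi],\qquad
   B\to D_{\pp,m}[1/\pi]\to A_{\pp,m,n}[1/\pi] \]
coincide. So $\pi^h\Lambda_n(x)$ maps into every $A_{\pp,m,n}$, and by
\ref{rings}.2 it lies in $A_{m,n}$. Since $h$ does not depend on $n$, the
$\Lambda_n$ define a homomorphism
\[ B\longrightarrow\bigl(\varprojlim_nA_{m,n}\bigr)[1/\pi]. \]
Let $\Lambda$ be its composite with the second map of \ref{rings}.3.
\end{proof}

\begin{Cor}\label{affinoid}
In the situation of \ref{lift}, let $V$ be the finite \'etale covering of
$\Spa(R[1/\pi],R)$ defined by $B$. Let $j$ be the inclusion of the open subset
$\{T_{a+1}\cdots T_b\ne0\}$ of $V$, and $M$ a finite abelian group of order
prime to $p$. Then $G_K^m$ acts trivially on $H^i(V_{C_K},j_!M)$ for all $i$.
\end{Cor}

\begin{proof}
Put $C=C_K$, and let $Y=Y_C(\xi,m+1)$ be the tube for the perfect algebra
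$P=S^\flat$. The ring $\O^+(Y)$ is $\pi$-adically complete and contains
$\xi/\pi^{m+1}$. So $W(S^\flat)\to\O^+(Y)$ extends to $D_{m+1}$, and the image
consists of $G_K$-invariant functions. Composing with $\Lambda$ we get a
continuous homomorphism $B\to\O(Y)$. It sends $R$, and hence its integral
closure, into $\O^+(Y)$. Thus it defines a $G_K$-equivariant morphism
\[ \varrho:Y\longrightarrow V_C . \]
Since $\Lambda(T_i)=[t_i]$ for $i\ge1$, we have $\varrho^*j_!M=M_\tau$ with
$\tau=t_{a+1}\cdots t_b$. By \ref{tube} it is now enough to show that
$\varrho^*$ is injective on $H^i(V_C,j_!M)$.

Embed $K_\infty$ into $C$. Let $\X_n$ be the adic generic fibre of
$R_n\widehat\otimes_{\O[\pi^{1/p^n}]}\O_C$, and let $\X_\infty$ be the generic
fibre of the completed direct limit of these rings. It is affinoid perfectoid.
For $n\le\infty$ put $V_n=V_C\times_{\X_0}\X_n$, with projection
$q_n:V_n\to V_C$. Then $V_\infty\sim\varprojlim V_n$, and therefore
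\[ H^i(V_\infty,q_\infty^*j_!M)=\varinjlim_nH^i(V_n,q_n^*j_!M) \]
(cf.\ \cite{SW13} Prop.~2.4.2 and \cite{Sch12} Prop.~7.16, Cor.~7.18).

For $n<\infty$ the map $q_n$ is finite. A geometric fibre consists of the
choices of $p^n$-th roots of the $T_i$ for which $\prod_{i\le a}T_i^{e_i/p^n}$
is the given root of $\pi$. It is not empty because $p\nmid e_0$, and the
$p$-group
\[ \Delta_n=\{\zeta\in\mu_{p^n}(C)^{d+1}:\zeta_0^{e_0}\cdots\zeta_a^{e_a}=1\} \]
acts transitively on it. Hence $j_!M=(q_{n*}q_n^*j_!M)^{\Delta_n}$, and this is
a direct summand of $q_{n*}q_n^*j_!M$. So all $q_n^*$, and with them
$q_\infty^*$, are injective on cohomology.

Finally, $S$ maps to $\O^+(V_\infty)$ by \ref{max}.2. The composite
$W(S^\flat)\to S\to\O^+(V_\infty)$ kills $\xi$, so it defines a $C$-morphism
$\iota:V_\infty\to Y$. Since $\theta\Lambda$ is the canonical map, we have
$\varrho\iota=q_\infty$. So $\varrho^*$ is injective.
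\end{proof}

\section{Ramification of nearby cycles}

From now on $\O$ is henselian and $k$ is perfect, as in the introduction.

\begin{Def}\label{pair}
Let $X$ be a scheme of finite type over $\O$ and $Z\subseteq X$ a closed subset.
\begin{enumerate}
\item We call $(X,Z)$ a \emph{log smooth pair} if, \'etale locally, $X$ is
\'etale over $\Spec Q$ for an algebra $Q$ as in (A), with $p\nmid e_0$, in such
a way that $Z$ is the zero set of $T_0\cdots T_b$. Then $X$ is regular, $Z$
contains $X_s$, and $U=X\setminus Z$ is smooth over $K$.
\item The pair is \emph{semi-stable} if one can take $e_0=\dots=e_a=1$.
\item Let $\F$ be a locally constant sheaf of finite abelian groups on $U$. For
a generic point $\pp$ of $X_s$ let $F_\pp$ be the fraction field of the
completed local ring and $e_\pp$ the valuation of $\pi$ in it. The \emph{largest
logarithmic slope} $r_\pp$ is the infimum of all $c>0$ such that $G^c_{F_\pp}$
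acts trivially on $\F$. We put
\[ r(\F)=\max_\pp\; r_\pp/e_\pp . \]
\end{enumerate}
\end{Def}

\begin{Rem}\label{nearby}
Let $\G$ be a constructible sheaf on $X_K$ killed by an integer prime to $p$.
The nearby cycles $R\Psi\G$ commute with proper direct images
(cf.\ \cite{SGA7} XIII) and with extensions of henselian discrete valuation
rings (cf.\ \cite{SGA45} Th.~finitude 3.7).

Let $\O$ be complete and $k$ algebraically closed. Then the stalk at a geometric
point $x$ of $X_s$ is given, $G_K$-equivariantly, by
\[ (R^i\Psi\G)_x=\varinjlim_R H^i\bigl(\Spa(R[1/\pi],R)_{C_K},\,\G\bigr), \]
where $R$ runs through the $\pi$-adic completions of the rings of the affine
\'etale neighbourhoods of $x$ in $X$ (cf.\ \cite{Hub96} Thm.~3.5.13).
\end{Rem}

\begin{Lem}\label{descent}
Let $u>0$ and let $n$ be prime to $p$.
\begin{enumerate}
\item If $G_K^u$ acts on a $\Z/n$-module and is trivial on the graded pieces of
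a finite stable filtration, then it acts trivially.
\item Let $q:X'\to X_K$ be finite. Let $\G$ be a constructible sheaf of
$\Z/n$-modules on $X_K$ which is extended by zero from an open subset. Assume
that over this subset $q$ is either a torsor under a finite constant group, or
\'etale of degree a fixed power of $p$. If $G_K^u$ acts trivially on all
$R^i\Psi(q_*q^*\G)$, then it acts trivially on all $R^i\Psi\G$.
\end{enumerate}
\end{Lem}

\begin{proof}
1.) There is an $h$ such that all $n^h$-th powers act trivially. In a pro-$p$
group every element is an $n^h$-th power.

2.) In the second case the trace shows that $\G$ is a direct summand of
$q_*q^*\G$. In the first case the \v Cech complex is a right resolution of $\G$
by finite direct sums of copies of $q_*q^*\G$. Its spectral sequence gives a
finite filtration of $R^i\Psi\G$ with trivial action on the graded pieces. Now
apply 1.\ to the stalks.
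\end{proof}

\begin{Thm}[Ramification bound for nearby cycles]\label{main}
Let $(X,Z)$ be a log smooth pair and $j:U\to X_K$ the inclusion. Let $\F$ be a
locally constant sheaf of finite abelian groups of order prime to $p$ on $U$,
tamely ramified at the generic points of $Z_K$. Then $G_K^u$ acts trivially on
$R^i\Psi(j_!\F)$ for all $i$ and all $u>r(\F)$.
\end{Thm}

\begin{proof}
Put $r=r(\F)$ and fix $u>r$, which we may take rational. We replace $\O$ by the
completion of its strict henselization. This changes neither $G_K^u$ nor the
nearby cycles. The fields $F_\pp$ are replaced by completions of unramified
extensions, so $r$ does not change either. The statement is \'etale local on
$X$, so we may assume that $X$ is affine and \'etale over $\Spec Q$.

\emph{Step 1: removing the ramification along $Z_K$.}
By Abhyankar's lemma and purity (cf.\ \cite{SGA1} XIII \S5) there is an integer
$e$, invertible in $K$, such that the pullback of $\F$ to
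\[ X'=X[T_{a+1}^{1/e},\dots,T_b^{1/e}] \]
extends to a locally constant sheaf on $X'_K$. The scheme $X'$ is again \'etale
over a chart (A), with the same exponents. At the generic points of the special
fibres the field extensions are separable with ramification index $1$. So by
\ref{AS}.3 the slopes do not increase. The map $X'\to X$ is a composite of two
finite maps. Over $U$ one of them is \'etale of $p$-power degree, and the other
is a torsor under a constant group. By \ref{descent}.2 and \ref{nearby} we may
replace $X$ by $X'$. So from now on $\F$ extends to a locally constant sheaf on
$X_K$, and $r_\pp\le e_\pp r$ for all $\pp$.

\emph{Step 2: a tame covering.}
Choose an integer $N$ prime to $pe_0$ with $Nu\ge Nr+3$. Put
\[ m=\lfloor Nr\rfloor+3,\qquad X'=X[T_0^{1/N},\dots,T_a^{1/N}],\qquad
   \pi'=\prod_{i\le a}T_i^{e_i/N}. \]
Then $\pi'^N=\pi$. So $X'$ is a scheme over the valuation ring $\O'$ of
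$K'=K(\pi^{1/N})$, and it is \'etale over the chart (A) for $(\O',\pi')$ with
the same exponents. The map $X'\to X_{\O'}$ is finite. On the generic fibre it
is a torsor under the kernel of the surjection
\[ \mu_N^{a+1}\longrightarrow\mu_N,\qquad
   \zeta\longmapsto\zeta_0^{e_0}\cdots\zeta_a^{e_a}. \]
By \ref{AS}.3 we have $G_K^u=G_{K'}^{Nu}\subseteq G_{K'}^m$. So by
\ref{descent}.2 and \ref{nearby} it is enough to show that $G_{K'}^m$ acts
trivially on the nearby cycles of the pullback of $j_!\F$ to $X'$, taken over
$\O'$.

Let $\pp'$ be a generic point of the special fibre of $X'$, lying over $\pp$.
The valuation of $\pi'$ at $\pp'$ is $e_\pp$, and $F_{\pp'}|F_\pp$ has
ramification index $N$. So $G^c_{F_{\pp'}}$ acts trivially on $\F$ for all
$c>Ne_\pp r$. Now
\[ e_\pp(m-1)-1\;\ge\;e_\pp(\lfloor Nr\rfloor+1)\;>\;Ne_\pp r . \]
By \ref{AS}.2 the non-logarithmic group $G_{F_{\pp'}}^{(e_\pp(m-1))}$ therefore
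acts trivially on $\F$.

\emph{Step 3: conclusion.}
We may assume that the regular scheme $X'$ is connected. Let $M$ be a stalk of
$\F$, and let $q$ be the $\mathrm{Aut}(M)$-torsor of isomorphisms $M\to\F$ over
the generic fibre of $X'$. Let $R$ be the completed ring of an affine scheme
\'etale over $X'$, and let $B$ be the finite \'etale algebra induced by $q$. By
Step~2 the pair $(R,B)$ satisfies the hypothesis of \ref{lift} over $\O'$. So by
\ref{affinoid} the group $G_{K'}^m$ acts trivially on
\[ H^i\bigl(\Spa(R[1/\pi'],R)_{C_{K'}},\,q_*q^*j_!\F\bigr)
   =H^i(V_{C_{K'}},j_!M). \]
By \ref{nearby} it acts trivially on all $R^i\Psi(q_*q^*j_!\F)$, and by
\ref{descent}.2 on all $R^i\Psi(j_!\F)$.
\end{proof}

\begin{Cor}[Leal's conjecture]\label{leal}
If in \ref{main} the scheme $X$ is proper over $\O$, then $G_K^u$ acts trivially
on $H^i_c(U_{\ol K},\F)$ and on $H^i(U_{\ol K},\F)$ for all $i$ and all
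$u>r(\F)$. The same holds for lisse $\ell$-adic sheaves, $\ell\ne p$, which are
tame along $Z_K$.
\end{Cor}

\begin{proof}
Proper base change gives an equivariant spectral sequence
\[ H^\mu\bigl(X_{\ol s},R^\nu\Psi(j_!\F)\bigr)\Longrightarrow
   H_c^{\mu+\nu}(U_{\ol K},\F). \]
So the first statement follows from \ref{main} and \ref{descent}.1. The dual of
$\F$ satisfies the same hypotheses, and Tate twists are unramified. So the
second statement follows by Poincar\'e duality. For an $\ell$-adic sheaf choose
a lattice, apply the above to its reductions modulo $\ell^n$, and pass to the
limit.
\end{proof}

\section{Swan conductors and stable reduction}

\begin{Cor}\label{swan}
Let $(X,Z)$ be a proper log smooth pair and $\ell\ne p$. Let $\F$ be a lisse
sheaf of $\mathbb F_\ell$- or $\ol{\mathbb Q}_\ell$-vector spaces on $U$, tame
along $Z_K$. Then for every $i$
\[ \Sw_K H^i_c(U_{\ol K},\F)\;\le\;r(\F)\cdot\dim H^i_c(U_{\ol K},\F). \]
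\end{Cor}

\begin{proof}
The Swan conductor is the sum of the slopes, counted with multiplicities. By
\ref{leal} every slope is at most $r(\F)$.
\end{proof}

\begin{Thm}[Stable reduction of coverings]\label{stable}
Let $(X,Z)$ be a proper log smooth pair of relative dimension one. Let $Y$ be a
smooth geometrically connected curve of genus at least $2$ over $K$, and let
$h:Y\to X_K$ be finite, \'etale over $U$ and tame along $Z_K$. Let $\ell\ge3$ be
a prime different from $p$, and put $r=r\bigl((h_*\Z/\ell)|_U\bigr)$. Then $Y$
has stable reduction over a finite Galois extension $L|K$ with
\[ \Gal(L|K)^u=1\qquad\text{for all } u>r . \]
\end{Thm}

\begin{proof}
The group $H^1(Y_{\ol K},\Z/\ell)$ is a quotient of
$H^1_c(U_{\ol K},h_*\Z/\ell)$. So by \ref{leal} the groups $G_K^u$, $u>r$, act
trivially on the $\ell$-torsion points of the Jacobian $J$ of $Y$. Let $L$ be
the field generated by these points. The upper numbering is compatible with
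quotients, so $\Gal(L|K)^u=1$ for $u>r$. By M.~Raynaud's criterion $J$ has
semi-abelian reduction over $L$ (cf.\ \cite{SGA7} IX Prop.~4.7). Hence $Y$ has
stable reduction over $L$ (cf.\ \cite{DM69} Thm.~2.4).
\end{proof}

\end{document}
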